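\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\Rre}{R^{\mathrm{re}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\mean}[1]{\bigl\langle #1\bigr\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The growth of Nichols algebras of diagonal type\\ over arbitrary fields}
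\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any field and in any rank, a Nichols algebra of diagonal type with connected Dynkin diagram has polynomial growth if its root system is finite, intermediate growth if it is affine, and exponential growth otherwise. An infinite root system forces growth at least $\exp(c\sqrt n)$, and this bound is optimal. In particular, finite Gelfand--Kirillov dimension is equivalent to finiteness of the root system in every characteristic.
\end{abstract}

\section*{Introduction}
Nichols algebras of diagonal type are the basic building blocks of pointed Hopf algebras over abelian groups. They are studied through the PBW basis of V.~Kharchenko~\cite{Kh} and the root system and Weyl groupoid of I.~Heckenberger~\cite{H06}. Those with a finite root system were classified in characteristic zero in~\cite{H09}. In positive characteristic this was done by I.~Heckenberger and J.~Wang in rank two~\cite{HW}, by J.~Wang in ranks three and four~\cite{W3,W4}, and by L.~Lei, C.~Yuan, C.~Qian and J.~Wang in higher rank~\cite{LYQW}.

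These results leave open how small the algebras outside the lists can be. N.~Andruskiewitsch, I.~Angiono and I.~Heckenberger conjectured that finite Gelfand--Kirillov dimension implies a finite root system~\cite{AAH1}, and proved this in rank two and for affine Cartan type~\cite{AAH2}. I.~Angiono and A.~Garc\'ia Iglesias completed the proof in~\cite{AG1,AG2}, using the list of~\cite{H09} and computer calculations. All of this work assumes characteristic zero, and we know of no earlier proof in positive characteristic. One difficulty is that over a finite field all real root vectors are nilpotent, and an infinite set of real roots can be so sparse that its PBW monomials grow only polynomially.

In this paper we determine the growth type in all ranks and over all fields. Let $b(n)$ be the dimension of the part of degree at most $n$, and assume that the Dynkin diagram is connected. Theorem~\ref{th:main} says that $b(n)$ grows polynomially in finite type, that
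\[
\exp(cn^{1/2})\le b(n)\le \exp(Cn^{2/3})
\]
in affine type, and that $b(n)\ge\exp(cn)$ in all other cases. This is an analogue of V.~Kac's theorem on the growth of contragredient Lie algebras~\cite{K68}. It follows that the tables of~\cite{W3}, and the lists in the other ranks, contain every connected diagram with $\liminf n^{-1/2}\log b(n)=0$. This growth condition cannot be relaxed to $\log b(n)=O(\sqrt n)$. To our knowledge the trichotomy and the optimal gap are new in characteristic zero as well. The proof of Theorem~\ref{th:main} uses no classification and no computer.

Section~\ref{se:pre} recalls roots and the Tits cone. It also uses the Casimir operator to show that many coefficients of the inverse Hilbert series vanish. Over a finite field this gives a linear relation between rotations of that series. If the growth is subexponential, these rotations are holomorphic and have no zeros in the polydisc, so the Wronskian method of Nevanlinna theory applies. Section~\ref{se:units} contains the two estimates that we need. In Section~\ref{se:finite} we deduce that subexponential growth forces finite or affine type over finite fields. Section~\ref{se:affine} proves the upper bound in affine type. The main theorem follows in Section~\ref{se:main} by specialization.

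The field $\Bbbk$ is arbitrary unless stated otherwise. We write $\N_0=\{0,1,2,\dots\}$ and $(N)_u=\sum_{0\le k<N}u^k$, where $N=\infty$ is allowed. The letters $c,C$ denote constants that may change from line to line.

\section{Preliminaries}\label{se:pre}
\subsection{Hilbert series and roots}
Let $I=\{1,\dots,\theta\}$, let $E_0=(\al_i)_{i\in I}$ be the standard basis of $\Z^I$, and let $(\omega_i)_{i\in I}$ be the dual basis. The \textbf{height} of $\al$ is $|\al|=\sum_i\omega_i(\al)$. Let $V$ have basis $(x_i)_{i\in I}$ and braiding $x_i\otimes x_j\mapsto q_{ij}x_j\otimes x_i$, with $q_{ij}\in\Bbbk^*$. Let $\chi$ be the bicharacter with $\chi(\al_i,\al_j)=q_{ij}$. The \textbf{Dynkin diagram} has vertex labels $q_{ii}$, and an edge labeled $\tilde q_{ij}=q_{ij}q_{ji}$ whenever $i\ne j$ and $\tilde q_{ij}\ne1$. We call $V$ \textbf{connected} if its diagram is.

The Nichols algebra $\cB=\cB(V)$ is graded by $\deg x_i=\al_i$. Put
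\[
H(t)=\sum_\al\dim\cB_\al\,t^\al,\qquad b(n)=\sum_{|\al|\le n}\dim\cB_\al .
\]
Since $\cB$ is generated in degree one, Fekete's lemma leaves two cases. Either $b(n)\ge e^{cn}$ for some $c>0$ and all $n$, or $H$ converges on the open unit polydisc. In the second case we call $V$ \textbf{subexponential}.

For an ordered basis $E=(e_i)_{i\in I}$ of $\Z^I$ and $J\subset I$, write $e_J=\{e_j\mid j\in J\}$. Let $V_{E,J}$ be the braided vector space with matrix $(\chi(e_i,e_j))_{i,j\in J}$. Let $H_{E,J}$ be the Hilbert series of its Nichols algebra, with generators in the degrees $e_j$. We omit $E$ if $E=E_0$, and $J$ if $J=I$. Set $a^E_{ii}=2$ and, for $j\ne i$,
\[
a^E_{ij}=-\inf\{m\in\N_0\mid (m+1)_{\chi(e_i,e_i)}\bigl(\chi(e_i,e_i)^m\chi(e_i,e_j)\chi(e_j,e_i)-1\bigr)=0\}.
\]
If these numbers are finite for all $j$, the \textbf{reflection} $r_iE=(e_j-a_{ij}^Ee_i)_{j\in I}$ is defined, and $r_ir_iE=E$. Let $N_\al=\inf\{n\ge1\mid(n)_{\chi(\al,\al)}=0\}$. The following facts hold over any field.
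\begin{enumerate}
\item[(F1)] $H=\prod_l(N_l)_{t^{\gamma_l}}$, where $\gamma_l\in\N_0^I\setminus\{0\}$ are the degrees of the PBW generators and $2\le N_l\le\infty$ \cite[Theorem~2]{Kh}.
\item[(F2)] $H/H_J$ is the Hilbert series of the subalgebra generated by the spaces $(\ad_c\cB(V_J))(x_i)$, $i\notin J$ \cite[Section~3]{AHS}. For $i\ne j$ one has $(\ad_cx_i)^m(x_j)\neq0$ if and only if $m\le-a^{E_0}_{ij}$ \cite[Lemma~3.2]{HW}.
\item[(F3)] If $r_iE$ is defined, then $H_E/(N_{e_i})_{t^{e_i}}=H_{r_iE}/(N_{e_i})_{t^{-e_i}}$ \cite{H06}, \cite[Theorem~3.12]{AHS}.
\end{enumerate}

A \textbf{base} is an ordered basis obtained from $E_0$ by successive reflections. We say that $V$ \textbf{admits all reflections} if $r_iE$ is defined for every base $E$ and every $i$. By (F3), if $V$ is subexponential, then so is $V_{E,J}$ for every base $E$. A splitting of the diagram into two parts with no edge between them is preserved by reflections. Hence $V_E$ is connected if and only if $V$ is.

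There is a unique factorization $H=\prod_\gamma h_\gamma(t^\gamma)$, where $\gamma$ runs over the primitive vectors of $\N_0^I$ and $h_\gamma\in1+u\Z[[u]]$. By (F1), the \textbf{ray factors} $h_\gamma$ have nonnegative coefficients. If $V$ is subexponential, the product in (F1) converges absolutely. Then $H$ has no zero in the polydisc, and $h_\gamma$ has none in the disc.

It is convenient to keep only primitive vectors as roots. Let $R_+=\{\gamma\mid h_\gamma\ne1\}$, call the elements of $R=R_+\cup-R_+$ \textbf{roots}, and put $h_{-\gamma}=h_\gamma$. By (F3) and induction, for every base $E$ each root lies in $\N_0E$ or in $-\N_0E$. We call it $E$-positive or $E$-negative accordingly. Moreover,
\begin{equation}\label{eq:HE}
H_{E,J}=\prod_{\gamma\in R\cap\N_0e_J}h_\gamma(t^\gamma),
\end{equation}
and passing from $E$ to $r_iE$ changes the sign of $\pm e_i$ only. The members of the bases form the set $\Rre$ of \textbf{real roots}. For these, $h_\beta=(N_\beta)_u$.

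Let $W$ be the group of automorphisms $w$ of $\Z^I$ that preserve $\chi$ and map $E_0$ to a base. It permutes the bases and the roots, and $h_{w\gamma}=h_\gamma$. Two bases with the same braiding matrix lie in the same $W$-orbit.

\subsection{The Tits cone}
\begin{defn}
Assume that $V$ admits all reflections. It is of \textbf{finite type} if $\Rre$ is finite. It is of \textbf{affine type} if $\Rre$ is infinite and there is a primitive $\delta\in\Z^I$, with strictly positive coordinates in every base, such that $\Rre$ is finite modulo $\Z\delta$. It is \textbf{minimal} if $\Rre$ is infinite and $V_{E,J}$ is of finite type for all bases $E$ and all $J\ne I$.
\end{defn}
Finite type is condition (1) of~\cite[Theorem~3.1]{W3}. It is equivalent to finiteness of the root system in the usual sense, see~\cite{HS}.

For a base $E$ let $C_E$ be the set of real linear forms that are nonnegative on $E$. The \textbf{Tits cone} is $\cT=\bigcup_EC_E$. Statements of the following kind are standard, compare~\cite{CMW}.

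\begin{lemma}\label{le:tits}
Assume that $V$ admits all reflections.
\begin{enumerate}
\item[(1)] A form $y$ lies in $\cT$ if and only if it is negative on only finitely many positive real roots. The cone $\cT$ is convex, and the non-real positive roots are nonnegative on it.
\item[(2)] $V$ is of finite type if and only if $\cT$ is the whole space. Then $R=\Rre$.
\item[(3)] If $V$ is minimal, then $V$ is connected and the interior of $\cT$ is $\cT\setminus\{0\}$.
\item[(4)] If $V$ is of affine type, then $V$ is minimal, $\cT\setminus\{0\}=\{y\mid y(\delta)>0\}$, and $R\subset\Rre\cup\{\pm\delta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $y\in C_E$, then the positive roots on which $y$ is negative are $E$-negative. So they are real and finite in number. Conversely, start with $E=E_0$ and replace $E$ by $r_iE$ as long as some $y(e_i)<0$. We call this the \textbf{descent} for $y$. The roots $e_i$ used in it are distinct positive real roots on which $y$ is negative. If there are only finitely many of those, the descent stops and $y\in\cT$. Convexity follows from this criterion.

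(2) Apply (1), in particular to the form $\al\mapsto-|\al|$.

(3) If $V$ were not connected, its real roots would be those of its components, hence finite in number. Let $0\ne y\in C_E$ and $J=\{j\mid y(e_j)=0\}$. By (2) for $V_{E,J}$, there are finitely many bases $E'$, obtained from $E$ by reflections in $J$, such that every form is nonnegative on $e'_J$ for one of them. For $i\notin J$ we have $y(e_i')=y(e_i)>0$. So the $C_{E'}$ cover a neighborhood of $y$. By (2), the origin is not an interior point.

(4) For $J\ne I$ the lattice $\Z e_J$ embeds into $\Z^I/\Z\delta$, so $V$ is minimal. If $y(\delta)>0$, then each coset of $\Z\delta$ contains only finitely many vectors of $\N_0^I$ on which $y$ is negative. Now use (1).
\end{proof}

\subsection{The Casimir operator}
Put $Q(\al)=\chi(\al,\al)\prod_iq_{ii}^{-\omega_i(\al)}$. The next lemma adapts the argument behind the Weyl--Kac character formula~\cite[Section~9.8]{K90}.

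\begin{lemma}\label{le:casimir}
If $t^\al$ has a nonzero coefficient in $1/H$, then $Q(\al)=1$.
\end{lemma}
\begin{proof}
Let $\cU=\cB\#\Bbbk\Z^I$, with group-like elements $g_\al$ of degree zero. Its antipode satisfies $S^2(x_i)=q_{ii}^{-1}x_i$. Consider $\N_0^I$-graded Yetter--Drinfeld modules $Y$ over $\cU$ with finite-dimensional components. For $y\in Y_\beta$ we require that $g_\al y=\chi(\al,\beta)y$, and that the component of $y_{(-1)}\otimes y_{(0)}$ in $\cU_0\otimes Y_\beta$ is $g_\beta\otimes y$.

The map $u(y)=S(y_{(-1)})y_{(0)}$ satisfies $u(ay)=S^2(a)u(y)$ by the Yetter--Drinfeld condition. Hence $\Omega(y)=\prod_iq_{ii}^{\omega_i(\beta)}u(y)$, $y\in Y_\beta$, is $\cU$-linear. It is also natural in $Y$. If $y\in Y_\beta$ has coaction $g_\beta\otimes y$, then $\Omega y=Q(\beta)^{-1}y$. Such a $y$ defines a morphism to $Y$ from the Verma module $Y(\beta)=\cU\otimes_{\cU_0}\Bbbk y$, whose coaction is $a\otimes y\mapsto a_{(1)}g_\beta S(a_{(3)})\otimes(a_{(2)}\otimes y)$. This module has Hilbert series $t^\beta H$, and $\Omega$ acts on it by $Q(\beta)^{-1}$.

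Suppose that $\Omega=\id$ on $Y\neq0$, and let $n$ be the lowest height occurring in $Y$. A homogeneous basis of the part of height $n$ gives a morphism $\bigoplus Y(\beta)\to Y$ in which all $Q(\beta)=1$. Its kernel and cokernel satisfy $\Omega=\id$ and live in heights greater than $n$. Iterating, we find that the Hilbert series of $Y$ is $H\sum_{Q(\beta)=1}c_\beta t^\beta$ with $c_\beta\in\Z$. Now take $Y=\Bbbk$.
\end{proof}

\subsection{Limits of braidings}\label{ss:limits}
Let $V_n$ be braided vector spaces of diagonal type and rank $\theta$, over varying fields. We call $V$ their \textbf{limit} if each element of $\Z[q_{ij}^{\pm1}]$, for all large $n$, vanishes at $V_n$ exactly when it vanishes at $V$. Every sequence has a subsequence with a limit. Indeed, after a diagonal argument each Laurent polynomial is eventually zero or eventually nonzero. Those that are eventually zero form a prime ideal, and $V$ is defined over its residue field.

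The number $\dim\cB_\al$ is the rank of the quantum symmetrizer, a matrix over $\Z[q_{ij}]$. So each coefficient of $H$, and of each ray factor, is the same for $V$ and $V_n$ when $n$ is large. Each base $E$ of $V$ is eventually a base of $V_n$, and the numbers $a_{ij}^E$ of $V_n$ converge to those of $V$, possibly to $-\infty$.

Conversely, the ring generated by the $q_{ij}^{\pm1}$ in $\Bbbk$ is a finitely generated domain. Any finite set of its nonzero elements stays nonzero in some finite quotient field. Thus every $V$ is the limit of \textbf{specializations} $V_n$ over finite fields. Their Hilbert series are bounded coefficientwise by $H$.

\section{Linear relations between units}\label{se:units}
A \textbf{unit} is a holomorphic function $F$ without zeros on the open unit polydisc of $\C^d$, with $F(0)=1$. For $s>0$ let $\mean{\cdot}_s$ be the mean over the torus $|t_1|=\dots=|t_d|=e^{-s}$. Thus $\mean{\log|F|}_s=0$ for a unit. Let $\partial=\sum_it_i\,\partial/\partial t_i$. On each slice $t=e^{-z}\tau$, where $|\tau_i|=1$ and $\operatorname{Re}z>0$, it acts as $-d/dz$. Put
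\[
\Wr(F_1,\dots,F_m)=\det(\partial^{\,j}F_a)_{0\le j<m,\,1\le a\le m},\qquad
\rho_s(F_1,\dots,F_m)=\mean{\log\bigl|s^{\binom m2}\Wr(F_1,\dots,F_m)\bigr|}_s .
\]
The first lemma is a version of the classical Wronskian proof of Borel's theorem on units. See~\cite{Ha} for the method.

\begin{lemma}\label{le:upper}
Let $F_0,\dots,F_m$ be units with $F_0=\sum_{a\ge1}c_aF_a$ and all $c_a\ne0$. Let $\psi(s)$ be either $1$ or $\log(e/s)$. If $\rho_s(F_1,\dots,F_m)\ge-C\psi(s)$ for all small $s$, then
\[
T(s):=1+\sum_a\mean{\bigl|\log|F_a/F_0|\bigr|}_s=O(\psi(s))\qquad(s\to0).
\]
\end{lemma}
\begin{proof}
Let $f_a=F_a/F_0=e^{g_a}$ and $U_a=\operatorname{Re}g_a$. The function $T$ is nonincreasing, because $|U_a|$ is subharmonic on discs through the origin. For $0\le a\le m$ let
\[
L_a=s^{\binom m2}\det(\partial^{\,j}f_b/f_b)_{0\le j<m,\,b\ne a}=s^{\binom m2}\Wr\bigl((F_b)_{b\ne a}\bigr)\Big/\prod_{b\ne a}F_b .
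\]
Then $L_a=\pm c_af_aL_0$ for $a\geq1$, and $\mean{\log|L_0|}_s=\rho_s(F_1,\dots,F_m)$. Since $U_0=0$ and $\mean{U_a}_s=0$, we get
\[
\tfrac12\mean{|U_a|}_s\le\mean{\max_bU_b}_s\le\mean{\max_b\log|L_b|}_s+C\psi(s).
\]
Each $L_b$ is a fixed polynomial in the functions $s^j\partial^{\,j}g_a$, $1\le j<m$. Let $0<h\le1/2$. By the Schwarz integral formula, $|s^j\partial^{\,j}g_a(e^{-s}\tau)|$ is at most $Ch^{-j}$ times the mean of $|U_a(e^{-z}\tau)|$ over the circle $|z-s|=hs$. Averaging over $\tau$ and using the concavity of the logarithm gives
\begin{equation}\label{eq:boot}
T(s)\le C\bigl(\psi(s)+\log(1/h)+\log T((1-h)s)\bigr).
\end{equation}

Choose $C_1\ge4$ large. If $T(s)\ge C_1\psi(s)$, then \eqref{eq:boot} with $h=1/T(s)$ gives $T((1-h)s)\ge2T(s)$. This step can be repeated indefinitely. Indeed, the successive values of $h$ sum to at most $1/2$, so all arguments stay in $[s/2,s]$, where $\psi\le2\psi(s)$. It follows that $T(s/2)=\infty$, which is absurd. Hence $T(s)<C_1\psi(s)$ for small $s$.
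\end{proof}

\begin{lemma}\label{le:lower}
Let $F_0,F_1$ be units such that $\rho_s(F_0,F_1)$ is bounded below for small $s$. Then $\mean{\bigl|\log|F_1/F_0|\bigr|}_s$ is unbounded as $s\to0$.
\end{lemma}
\begin{proof}
Write $F_1/F_0=e^g$, $P=(1+(\operatorname{Re}g)^2)^{1/2}$ and $\Phi(s)=\mean{P}_s$. The Laplacian of $P$ on a slice is $P^{-3}|\partial g|^2$. Hence $\Phi''(s)=\mean{P^{-3}|\partial g|^2}_s$. By concavity of the logarithm,
\[
2\rho_s(F_0,F_1)=\mean{\log|s\,\partial g|^2}_s\le\log(s^2\Phi''(s))+3\log\Phi(s).
\]
If $\Phi$ were bounded, we would have $\Phi''(s)\ge cs^{-2}$ with $c>0$ for small $s$. Integrating twice gives $\Phi(s)\to\infty$, a contradiction.
\end{proof}

\section{Root systems over finite fields}\label{se:finite}
In this section $\Bbbk$ is finite, of characteristic $p$. Then $V$ admits all reflections, and $W$ has finitely many orbits on the bases. Put $M=p(|\Bbbk|-1)$. Every $N_\al$ divides $M$, and $Q$ is periodic modulo $M$.

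Let $\Xi$ be the group of all $\zeta\in(\C^*)^I$ with $\zeta_i^M=1$ for all $i$. If $i$ and $j$ are joined by an edge, then $Q(\al_i+\al_j)=\tilde q_{ij}\ne1$. By Lemma~\ref{le:casimir}, the series $1/H$ has no term with exponent in $\al_i+\al_j+M\Z^I$. This says that
\begin{equation}\label{eq:rel}
\sum_{\zeta\in\Xi}\frac{\zeta^{-\al_i-\al_j}}{H(\zeta t)}=0 .
\end{equation}

\subsection{Uniform bounds}
For finite type the next lemma also follows from~\cite{HW}. Over $\C$, the affine diagrams of rank two are listed in~\cite{Cu}. The deletion argument below goes back to~\cite{CC}.

\begin{lemma}\label{le:rank2}
Only finitely many sets $\Rre\subset\Z^2$ arise from spaces of rank two and of finite or affine type over finite fields.
\end{lemma}
\begin{proof}
We may restrict to connected diagrams. Alternating reflections list the real roots as $\pm\beta_k$, $k\in\Z$, where $\beta_0=-\al_2$, $\beta_1=\al_1$ and $\beta_{k-1}+\beta_{k+1}=c_k\beta_k$. The integers $c_k\ge1$ are the successive numbers $-a_{ij}^E$. Over a finite field the sequence $(c_k)$ is periodic.

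We first show that its mean is at most $3$ in finite and affine type. In affine type the numbers $m_k=\det(\beta_k,\delta)$ are positive, bounded, and satisfy the same recurrence. So they are periodic. If they are constant, all $c_k$ equal $2$. Otherwise a maximal term with a smaller neighbor has $c_k=1$. Deleting it from each period lowers the period by $1$ and the sum of the $c_k$ over a period by $3$. The claim follows by induction. In finite type with $r$ positive roots, we repeatedly delete a highest non-simple positive root in the same way, and obtain $c_1+\dots+c_r=3r-6$.

Suppose that the lemma fails. Choose connected $V_n$ of finite or affine type, with pairwise different sets of real roots and with a limit $V$. The field of $V$ need not be finite.

We claim that $V$ admits all reflections. If not, after a change of base and numbering we have $a^{E_0}_{12}=-\infty$. By (F2),
\[
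H=(1-t_1)^{-1}(1+Xt_2+Yt_2^2+\cdots),\qquad X=(1-t_1)^{-1},\quad Y\in\Z[[t_1]].
\]
By Lemma~\ref{le:tits}, all ray factors of $V_n$ except at most one have coefficients in $\{0,1\}$. The same then holds for $V$. Counting pairs of distinct rays of $t_2$-degree one, we see that $t_1^k$ has coefficient $k/2+O(1)$ in $Y$. The coefficient of $t_2^2$ in $1/H$ is $(1-t_1)(X^2-Y)$. It is not a polynomial, since $X^2-Y$ has unbounded coefficients. By Lemma~\ref{le:casimir},
\[
q_{11}^{k(k-1)}\,\tilde q_{12}^{\,2k}\,q_{22}^2=1
\]
for infinitely many $k$. So every homomorphism to $\Z$ from the group generated by the three labels is zero, and the labels have a common finite order $m$. For large $n$, all labels of all reflections of $V_n$ are then $m$-th roots of unity. The sequence $(c_k)$ of $V_n$ therefore has a period at most $2m^3$, and $c_k\le6m^3$. This contradicts $a_{12}^{E_0}\to-\infty$.

Next we claim that the sequence of diagrams of $V$ is periodic. This is clear if the labels are roots of unity. Otherwise, composing $\al\mapsto\chi(\al,\al)$ with a suitable homomorphism to $\Z$ gives a nonzero quadratic form, which vanishes on at most two lines. Any three consecutive $\beta_k$ lie on different lines. So $\chi(\beta_k,\beta_k)$ has infinite order for infinitely many $k$. At such a vertex the edge label is $\chi(\beta_k,\beta_k)^{-c_k}$, and the reflection fixes the diagram. The sequence of diagrams is symmetric about each such position. Two symmetries make it periodic.

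One period is described by finitely many polynomial equations and inequations. Hence $V_n$ has the same sequence $(c_k)$ as $V$ for large $n$, a contradiction.
\end{proof}

Fix an integer $L$ that exceeds $|\det(\beta,\beta')|$ for all pairs of roots in all the finite sets of Lemma~\ref{le:rank2}.

\begin{lemma}\label{le:cong}
Let $\beta,\beta'$ be linearly independent real roots. Assume that $V$ is of finite type, or that $V$ is minimal with $\cT\setminus\{0\}=\{y\mid y(\delta)>0\}$ for some $\delta\in\Z^I$ outside $\Q\beta+\Q\beta'$. Then $\beta\not\equiv\beta'\pmod L$.
\end{lemma}
\begin{proof}
There is $y\in\cT$ whose kernel in $\Q^I$ is $\Q\beta+\Q\beta'$. Let $y\in C_E$ and $J=\{j\mid y(e_j)=0\}$. Then $|J|=2$, and $\beta,\beta'$ are roots of $V_{E,J}$, which is of finite type. Their determinant in the basis $e_J$ is not divisible by $L$.
\end{proof}

\begin{prop}\label{pr:bounds}
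There is a constant $C$, depending only on $\theta$, with the following properties. If $V$ is of finite type, all positive roots have height at most $C$. If $V$ is of affine type, then $|\delta|\le C$, and for each $\beta\in\Rre$ all $2\times2$ minors of $(\beta,\delta)$ have absolute value at most $C$.
\end{prop}
\begin{proof}
By Lemma~\ref{le:rank2} we may assume that $\theta\ge3$, and all $a_{ij}^E$ are bounded. So the roots used in the first $n$ steps of a descent have height bounded in terms of $n$. In finite type there are at most $L^\theta$ positive roots by Lemma~\ref{le:cong}, and the descent for $\al\mapsto-|\al|$ uses all of them.

Let $V$ be of affine type, and let $y\ne0$ with $y(\delta)=0$. The descent for $y$ does not stop. Two of its first $L^\theta+1$ roots are congruent modulo $L$. By Lemma~\ref{le:cong} they span a plane through $\delta$, and $y$ does not vanish on this plane. Repeat this with a nonzero form that does vanish on it. Then $\Q\delta$ is the intersection of two planes spanned by bounded vectors, so $\delta$ is bounded. Applied to $V_E$, this bounds the coordinates of $\delta$ in every base.

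Up to sign, each minor is $\det(\beta,(\al_j)_{j\in J},\delta)$ for some $J$ with $|J|=\theta-2$. If it is nonzero, choose $y$ with $y(\delta)=1$ that vanishes on $\beta$ and on these $\al_j$. Let $y\in C_E$. Then $\beta$ and the $\al_j$ are roots of some $V_{E,J'}$ of finite type. So all $\theta$ vectors have bounded coordinates in $E$, and their determinant is bounded.
\end{proof}

\subsection{Hyperbolic automorphisms}
The next proposition is the central step. A hyperbolic symmetry gives a lower bound for Wronskians that is so strong that Lemmas~\ref{le:upper} and~\ref{le:lower} contradict each other.

\begin{prop}\label{pr:hyp}
Let $V$ be connected, let $J=I\setminus\{a,b\}$ with $a\ne b$, and assume that $V_J$ is of finite type. Let $w\in W$ fix $\al_j$ for all $j\in J$ and satisfy $w\equiv\id\pmod M$. Assume that $w$ acts on $\Z^I/\Z^J$ with determinant $1$ and trace greater than $2$. Then $V$ is not subexponential.
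\end{prop}
\begin{proof}
Suppose that $V$ is subexponential. We identify $\Z^I/\Z^J$ with $\Z^2$ and view forms on $\Z^2$ as forms on $\Z^I$. Put $\omega=\omega_a+\omega_b$ and
\[
K=H_J/H=\prod_{\gamma\in R_+\setminus\Z^J}h_\gamma(t^\gamma)^{-1}.
\]

\emph{Step 1. A relation between distinct units in two variables.}
Let $i_1,\dots,i_r$ be a shortest path in the diagram from a vertex $i_1$ to $\{a,b\}$. Then $z=(\ad_cx_{i_1})\cdots(\ad_cx_{i_{r-1}})(x_{i_r})$ is nonzero, by induction on $r$. Indeed, if $z=(\ad_cx_{i_1})(z')$, the component of $\Delta(z)$ in $\cB_{\al_{i_1}}\otimes\cB$ is $(1-\tilde q_{i_1i_2})x_{i_1}\otimes z'$. By (F2), the exponents occurring in $K^{-1}$ therefore generate $\Z^I$. So the series $K(\zeta t)$, $\zeta\in\Xi$, are pairwise distinct.

The algebra $\cB(V_J)$ is finite-dimensional. Hence $H_J$ is a polynomial, and $|\al|\le C(\omega(\al)+1)$ whenever $\cB_\al\ne0$. It follows that $K$ is a power series in $t_a,t_b$ whose coefficients are polynomials in $t_J=(t_j)_{j\in J}$. It also follows that
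\begin{equation}\label{eq:conv}
\sum_{\gamma\in R_+\setminus\Z^J}\bigl(h_\gamma(e^{-y(\gamma)})-1\bigr)<\infty\qquad\text{for }y\in\Gamma_0:=\R_{>0}\,\omega_a+\R_{>0}\,\omega_b .
\end{equation}
Fix a value $\tau$ of $t_J$, with all $|\tau_j|=1$, such that all $H_J(\zeta\tau)$ are nonzero and the functions
\[
F_\zeta(t_a,t_b)=K(\zeta t)\big|_{t_J=\tau}
\]
are pairwise distinct. This excludes only the zeros of finitely many nonzero polynomials. From now on $t_J=\tau$. The $F_\zeta$ are units by \eqref{eq:conv}, and they are linearly dependent by \eqref{eq:rel}.

We shall prove that every linearly independent subfamily $\mathbf F=(F_{\zeta_1},\dots,F_{\zeta_m})$ satisfies
\begin{equation}\label{eq:key}
\rho_s(\mathbf F)\ge-C\qquad\text{for all small }s.
\end{equation}
This suffices. Take a minimal linear relation among the $F_\zeta$. By Lemma~\ref{le:upper}, $\mean{\bigl|\log|F/F'|\bigr|}_s$ is bounded for any two of its members $F,F'$. Distinct units are linearly independent, so this contradicts \eqref{eq:key} and Lemma~\ref{le:lower}.

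\emph{Step 2. Continuation to a distant chamber.}
Let $k\ge1$, and let $\Lambda_k$ be the set of positive roots that are $w^kE_0$-negative. It is a finite set of real roots outside $\Z^J$. Put
\[
G(t)=\prod_{\beta\in\Lambda_k}\frac{1-t^{M\beta}}{(N_\beta)_{t^\beta}}\ \prod_{\gamma\in R_+\setminus(\Lambda_k\cup\Z^J)}h_\gamma(t^\gamma)^{-1}.
\]
The first product is a polynomial. We say that $t$ lies over a form $y$ if $|t^\al|=e^{-y(\al)}$ for all $\al$. The part of the sum \eqref{eq:conv} that belongs to the second product converges on $\Gamma_0$. By $W$-invariance it also converges on $\Gamma_k=\{y\mid y\circ w^k\in\Gamma_0\}$. It is convex in $y$, so it converges on the convex hull $\Gamma$ of these two cones. Thus all $G(\zeta t)$ are holomorphic over $\Gamma$.

Let $\sigma$ be the substitution $t^\al\mapsto t^{w^k\al}$, and let $\nu=\sum_{\beta\in\Lambda_k}(M-N_\beta+1)\beta$. Using \eqref{eq:HE} and $(N)_u=u^{N-1}(N)_{u^{-1}}$, we find
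\begin{equation}\label{eq:two}
G=K\prod_{\beta\in\Lambda_k}(1-t^{M\beta})\ \text{ over }\Gamma_0,\qquad
G=\pm t^\nu(\sigma K)\prod_{\beta\in\Lambda_k}(1-t^{-M\beta})\ \text{ over }\Gamma_k .
\end{equation}
The two products over $\Lambda_k$ are invariant under $t\mapsto\zeta t$. The substitution $\sigma$ fixes $t_J$, and it commutes with $t\mapsto\zeta t$ because $w\equiv\id\pmod M$. On monomials in $t_a,t_b$ it acts through $w^k$, up to constants of modulus one.

\emph{Step 3. A lower bound for the Wronskian.}
For a form $v$ on $\Z^2$ let $\Wr_v$ be the Wronskian for the derivation $t^\mu\mapsto v(\mu)t^\mu$. Fix $y'\in\Gamma_0$ injective on $\Z^2$, and order the monomials by $y'$. The span of $\mathbf F$ has a basis with distinct lowest exponents $\mu_1,\dots,\mu_m\in\N_0^2$. Let $\mu=\sum_i\mu_i$. The Vandermonde determinant gives
\begin{equation}\label{eq:vdm}
\Wr_v(\mathbf F)=c_0\prod_{i<j}v(\mu_j-\mu_i)\,t^\mu+\text{higher terms},
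\end{equation}
where $c_0\ne0$ does not depend on $v$.

Now take $v=s\omega$ and $\Psi=\Wr_v(G(\zeta_1t),\dots,G(\zeta_mt))$. For $y\in\Gamma$ let $\Theta(y)$ be the mean of $\log|\Psi|$ on the torus over $y$. As a torus mean of a plurisubharmonic function, $\Theta$ is convex; it is the Ronkin function of $\Psi$~\cite{Ro}. Multiplying $m$ functions by $g$ multiplies their Wronskian by $g^m$. So the first formula in \eqref{eq:two} gives $\Theta(v)=\rho_s(\mathbf F)$.

Consider the half-line $y_r=v+r\,y'\circ w^{-k}$, $r\ge0$. It lies in $\Gamma$, and in $\Gamma_k$ for large $r$. Assume that $c_1=c_0\prod_{i<j}v(w^k(\mu_j-\mu_i))$ is nonzero. By \eqref{eq:vdm} and the second formula in \eqref{eq:two},
\[
\Theta(y_r)+y_r(m\nu+w^k\mu)\longrightarrow\log|c_1|\qquad(r\to\infty).
\]
A convex function on a half-line with a finite limit is nonincreasing. Evaluating at $r=0$, we obtain
\begin{equation}\label{eq:est}
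\rho_s(\mathbf F)\ge\log|c_0|+\sum_{i<j}\log\bigl|s\,\omega(w^k(\mu_j-\mu_i))\bigr|-ms\,\omega(\nu)-s\,\omega(w^k\mu).
\end{equation}

\emph{Step 4. The choice of $k$.}
Let $\lambda>1$ be the larger eigenvalue of $w$ on $\Z^2$. It is irrational, and so are the eigendirections. Hence $\lambda^{-k}\omega\circ w^k$ converges to a form that is injective on $\Z^2$. A root in $\Lambda_k$ changes from $w^lE_0$-positive to $w^{l+1}E_0$-negative for some $0\le l<k$. Thus $\Lambda_k\subset\bigcup_{0\le l<k}w^l\Lambda_1$, and $\omega(\nu)=O(\lambda^k)$.

Choose $k$ with $1\le s\lambda^k<\lambda$. For small $s$ we then have $c_1\neq0$, and every term on the right of \eqref{eq:est} is bounded. This proves \eqref{eq:key}.
\end{proof}

\subsection{Subexponential growth}
\begin{prop}\label{pr:min}
If $V$ is minimal and subexponential, then $V$ is of affine type. Moreover, a subgroup of finite index in $W$ fixes $\delta$ and acts trivially on $\Z^I/\Z\delta$, and $\Rre+d\delta=\Rre$ for some $d\ge1$.
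\end{prop}
\begin{proof}
Let $a\ne b$, $J=I\setminus\{a,b\}$ and $\Pi=\R\omega_a+\R\omega_b$. By Lemma~\ref{le:tits}, $\Pi^+=\Pi\cap\cT\setminus\{0\}$ is an open convex sector containing $\omega_a$ and $\omega_b$. Call a base \emph{adapted} if it contains all $\al_j$, $j\in J$.

Let $y\in\Pi^+$ have kernel $\Z^J$ in $\Z^I$, and let $y\in C_E$. The members of $E$ on which $y$ vanishes form a basis $e_{J'}$ of $\Z^J$, and $V_{E,J'}$ is of finite type. After reflections in $J'$ we may assume that they all have positive height. Then $e_{J'}$ and $(\al_j)_{j\in J}$ generate the same cone, so $E$ is adapted. Thus the closed cones $C_E\cap\Pi$, for adapted $E$, cover a dense subset of $\Pi^+$. There are infinitely many of them, because $\Pi^+$ is not closed in $\Pi\setminus\{0\}$.

Choose two adapted bases with different cones $C_E\cap\Pi$ which agree in the positions of the $\al_j$, in their braiding matrices, in their determinants, and modulo $M$. The map $w\in W$ from one to the other fixes the $\al_j$ and is the identity modulo $M$. It acts on $\Pi$ nontrivially and with determinant $1$. It preserves $\Pi^+$, and hence each boundary ray of $\Pi^+$. So its trace on $\Pi$ is at least $2$, and by Proposition~\ref{pr:hyp} it equals $2$. Both boundary rays then lie on the unique eigenline, which is rational. Hence the closure of $\cT$ contains a line $\R(\omega_a-c_{ab}\omega_b)$ with $c_{ab}\in\Q_{>0}$.

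For fixed $a$ these lines span a rational hyperplane. Since $\cT$ is convex and is not the whole space, $\cT\setminus\{0\}=\{y\mid y(\delta)>0\}$ for a primitive $\delta\in\Z^I$. This vector is fixed by $W$ and has positive coordinates in every base.

By Lemma~\ref{le:cong}, the real roots lie in finitely many planes $\Q\beta+\Q\delta$, which $W$ permutes. Hence a subgroup $W_0$ of finite index acts trivially on $\Z^I/\Z\delta$. It has finitely many orbits on $\Rre$, so $V$ is of affine type.

The hyperplane $\{y\mid y(\delta)=1\}$ is covered by the $W_0$-translates of finitely many simplices. A real root $\beta$ is unbounded on this hyperplane, so it is not fixed by $W_0$. Thus $u\beta=\beta+k\delta$ for some $u\in W_0$ and $k\ne0$. The same $u$ and $k$ work for all of $\beta+\Z\delta$. Let $d$ be a common multiple of these finitely many $k$.
\end{proof}

\begin{prop}\label{pr:finitefield}
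If $V$ is connected and subexponential, then it is of finite or affine type.
\end{prop}
\begin{proof}
Assume that $V$ is not of finite type. Choose a base $E$ and $J\subset I$ such that $V_{E,J}$ is not of finite type and $|J|$ is as small as possible. Then $V_{E,J}$ is minimal, so Proposition~\ref{pr:min} applies to it. Let $\delta$ and $d$ be as there.

Suppose that $J\ne I$. After a change of base and a restriction we may assume that $E=E_0$ and $I=J\cup\{j\}$, where $j$ is joined to a vertex of $J$. Let $J'\subsetneq J$ be the set of vertices not joined to $j$. We shall find more PBW generators than \eqref{eq:rel} allows.

\emph{Step 1. Generators of degree one in $x_j$.}
Let $\Sigma$ be the set of degrees $\gamma_l$ in (F1) with $\omega_j(\gamma_l)=1$. A \emph{$J$-base} is a base obtained from $E_0$ by reflections in $J$. For a $J$-base $E$ we have $H_E/H_{E,J}=H/H_J$. So (F2) gives
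\begin{equation}\label{eq:sigma}
e_j\in\Sigma\subset e_j+\N_0e_J,\qquad \Sigma\setminus\{e_j\}\subset\Sigma+e_J .
\end{equation}

If $e_j=\al_j$, then all positive $E$-negative roots lie in $\Z^{J'}$. To see this, run the descent in $V_J$ for a form that is strictly positive on $e_J$. It ends in a $J$-base with the same positive roots as $E$, and hence with the same $j$-th member by \eqref{eq:sigma}. A step at the vertex $i$ adds $-a_{ij}$ times a positive root to the $j$-th member. So every step is at a vertex not joined to $j$. Such a step does not change the edges at $j$. Hence all steps are in $J'$, which proves the assertion.

Let $\gamma\notin\Z^{J'}$ be a positive real root of $V_J$. Among the $J$-bases $E$ for which $\gamma$ is $E$-negative, choose one with the fewest positive $E$-negative roots. No member of $e_J$ other than $-\gamma$ is a negative root, since reflecting at it would lower that number. Also $e_j\ne\al_j$. By \eqref{eq:sigma} there is $i\in J$ with $\al_j-e_i\in\Sigma\subset\al_j+\N_0^J$. Then $e_i=-\gamma$, so
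\begin{equation}\label{eq:many}
\al_j+\gamma\in\Sigma .
\end{equation}

\emph{Step 2. Counting.}
The subgroup of $W$ that preserves the set of $J$-bases has finitely many orbits on it. So its image in $\operatorname{Aut}(\Z^J)$ is infinite. By Proposition~\ref{pr:min} it contains an element $u\equiv\id\pmod M$ that fixes $\delta$, acts trivially on $\Z^J/\Z\delta$, and has infinite order on $\Z^J$. We have $u\Sigma=\Sigma$.

Write $u\al_j=\al_j+\eta$ with $\eta\in\Z^J$. Since $V_{J'}$ is of finite type, Step~1 applied to the bases $u^lE_0$ shows that $\eta\ne0$. If $\eta\in\Q\delta$, then $\al_j+\Z\eta\subset\Sigma$, contrary to \eqref{eq:sigma}. So $\eta\notin\Q\delta$.

Let $\zeta\in\Xi$ with $\zeta\ne\pm(1,\dots,1)$. There is $\gamma\in\{\pm\al_i\mid i\in J\}$ with $\zeta^{\al_j+\gamma}\ne1$. By \eqref{eq:many}, the vectors
\[
u^l(\al_j+\gamma+kdM\delta)=u^l(\al_j+\gamma)+kdM\delta
\]
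lie in $\Sigma$ for all $l\ge0$ and all large $k$. They are congruent to $\al_j+\gamma$ modulo $M$. They are pairwise distinct, since modulo $\Z\delta$ they equal $\al_j+\gamma+l\eta$. Their heights are $O(l^2+k)$, since $(u-\id)^3=0$. Therefore
\begin{equation}\label{eq:count}
\#\{l\mid |\gamma_l|\le n,\ \zeta^{\gamma_l}\ne1\}\ge cn^{3/2}\qquad\text{for large }n .
\end{equation}

\emph{Step 3. The contradiction.}
Consider the units $F_\zeta(z)=1/H(z\zeta)$ in one variable, and let $F_{\mathbf1}$ belong to the identity of $\Xi$. For $0<x<1$ and an $M$-th root of unity $\xi$ we have $|(N)_{\xi x}|\le(N)_x$. If moreover $\xi\ne1$ and $x\ge1/e$, then grouping consecutive terms in pairs gives $|(N)_{\xi x}|\le(1-c)(N)_x$, with $c>0$ independent of $N\ge2$ and $x$. By (F1),
\begin{equation}\label{eq:point}
\log|F_\zeta/F_{\mathbf1}|(e^{-s})\ge c\,\#\{l\mid |\gamma_l|\le1/s,\ \zeta^{\gamma_l}\ne1\}.
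\end{equation}
In particular $F_\zeta\ne F_{\mathbf1}$ for $\zeta\neq\mathbf1$. By \eqref{eq:rel}, $F_{\mathbf1}$ is a linear combination, with nonzero coefficients, of a linearly independent family $\mathbf F$ of other $F_\zeta$. This family has at least two members, so one of them has $\zeta\ne\pm\mathbf1$.

The function $\Wr(\mathbf F)$ is holomorphic in the disc and not identically zero. Jensen's formula gives $\rho_s(\mathbf F)\ge-C\log(e/s)$. By Lemma~\ref{le:upper} and the Poisson formula on the circle of radius $e^{-s/2}$, the left side of \eqref{eq:point} is $O(s^{-1}\log(e/s))$. By \eqref{eq:count} the right side is at least $cs^{-3/2}$. This contradiction shows that $J=I$.
\end{proof}

\section{Nichols algebras of affine type}\label{se:affine}
In this section $V$ is of affine type over an arbitrary field. We use a decomposition of Harder--Narasimhan type. Compare~\cite{Re}, and the subquotients attached to slopes in~\cite[Section~3]{AAH2}.

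Choose an additive map $f\colon\Z^I\to\R$ with kernel $\Z\delta$, and draw $\al$ as the point $(|\al|,f(\al))$ of the plane. The \textbf{slope} of $\al\in\N_0^I\setminus\{0\}$ is $f(\al)/|\al|$. Vectors with equal slopes are proportional.

For $x\in\cB_\al$ let $D(x)$ be the set of $\beta$ such that $\Delta(x)$ has a nonzero component in $\cB_\beta\otimes\cB_{\al-\beta}$. Then $D(xx')\subset D(x)+D(x')$. Let $\cB_\al^{ss}$ be the space of those $x\in\cB_\al$ for which no nonzero element of $D(x)$ has smaller slope than $\al$.

A \textbf{composition} $\bg=(\gamma_1,\dots,\gamma_r)$ of $\al$ is a sequence in $\N_0^I\setminus\{0\}$ with sum $\al$. We draw it as the polygon through its partial sums, and call it \textbf{convex} if the slopes increase strictly. Let $\Delta_{\bg}$ be the component of the iterated coproduct in $\bigotimes_i\cB_{\gamma_i}$.

\begin{lemma}\label{le:HN}
\begin{enumerate}
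\item[(1)] Let $\bg$ be convex, let $z_i\in\cB^{ss}_{\gamma_i}$, and let $z$ be the product of the $z_i$ in any order. Then $D(z)$ lies on or above $\bg$, and $\Delta_{\bg}(z)=c\,z_1\otimes\dots\otimes z_r$. Here $c\ne0$ depends only on $\bg$ and the order.
\item[(2)] Multiplication $\bigoplus_{\bg\ \mathrm{convex}}\cB^{ss}_{\gamma_1}\otimes\dots\otimes\cB^{ss}_{\gamma_r}\to\cB_\al$ is bijective. If $D(x)$ lies on or above the graph of a convex function, then so does every $\bg$ occurring in $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\kappa$ lie strictly between the slopes of $\gamma_j$ and $\gamma_{j+1}$. On $D(z_i)$ the function $\beta\mapsto f(\beta)-\kappa|\beta|$ has its unique minimum at $\gamma_i$ if $i\le j$, and at $0$ if $i>j$. The same holds for $j=0$ and $j=r$, with $\kappa$ below or above all slopes. Hence $\sum_iD(z_i)$ lies on or above $\bg$, and each vertex of $\bg$ arises in only one way. This gives both claims.

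(2) Let $x\ne0$. Among the convex $\bg$ with $\Delta_{\bg}(x)\ne0$, which include $(\al)$, choose one whose polygon has the smallest integral. Then $\Delta_{\bg}(x)\in\bigotimes_i\cB_{\gamma_i}^{ss}$. Otherwise some refinement of $\bg$, with a new vertex below $\bg$, has a nonzero component. By coassociativity so does its lower convex hull, which has a smaller integral.

By (1) we can subtract from $x$ a sum of products of type $\bg$ so that $\Delta_{\bg}$ vanishes. Among the other convex compositions this affects only those with a larger integral. The process therefore ends with $x=0$. This proves surjectivity. It also proves the last claim, because the vertices of $\bg$ lie in $D(x)$. For injectivity, apply $\Delta_{\bg}$ to a relation, where $\bg$ has the smallest integral among the types in the relation.
\end{proof}

By uniqueness of the ray factors, $h_\gamma(u)=1+\sum_{k\ge1}\dim\cB^{ss}_{k\gamma}\,u^k$ for primitive $\gamma$. By Lemma~\ref{le:tits}(4), for any $\gamma\in\N_0^I$ with $f(\gamma)\ne0$ the space $\cB_\gamma^{ss}$ is spanned by one vector $z_\gamma$. This vector is zero unless $\gamma$ is a multiple of a real root. The remaining factor $h_\delta$ is the Hilbert series of the subalgebra $A=\Bbbk\oplus A^+$, where $A^+=\bigoplus_{k\ge1}\cB^{ss}_{k\delta}$.

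\begin{prop}\label{pr:affine}
If $V$ is of affine type, then $b(n)\le\exp(Cn^{2/3})$.
\end{prop}
\begin{proof}
For $r\in\R$ let $P_r$ be the span of all $x\in\cB_\al$ with $f(\al)=r$ and $f\ge\min(r,0)$ on $D(x)$. Then $P_0=A$, and $P_rP_s\subset P_{r+s}$ if $rs\ge0$. By Lemma~\ref{le:HN}, $P_{\ge0}=\bigoplus_{r\ge0}P_r$ is spanned by the ordered products with nonnegative slopes, and $P_{\le0}$ by those with nonpositive slopes. Hence
\[
\cB=P_{\le0}+\cB P_{>0}=P_{\ge0}+P_{<0}\cB=A\oplus(P_{<0}\cB+\cB P_{>0}).
\]
The resulting projection $\pi\colon\cB\to A$ is a graded map of $A$-bimodules. For $r>0$ we obtain ideals of $A$,
\[
\mathfrak a_r=\pi(P_rP_{-r})=\pi(P_r\cB)=\pi(\cB P_{-r}),\qquad \mathfrak a_{<r}=\sum_{0<s<r}\mathfrak a_s .
\]
Since $x_i\in P_{f(\al_i)}$ and $f(\al_i)\ne0$, we have $A^+=\sum_i\pi(x_i\cB)=\sum_{0<r\le r_0}\mathfrak a_r$, where $r_0=\max_if(\al_i)$. The set $f(\Rre)$ is finite, so only finitely many $r\in(0,r_0]$ have $P_r\neq0$.

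For each such $r$ and all $\gamma,\gamma'\in\N_0^I$ with $f(\gamma)=r=-f(\gamma')$, put $g_{\gamma,\gamma'}=\pi(z_\gamma z_{\gamma'})$. Write $P_r'=\sum_{0<s<r}P_sP_{r-s}$ and $P'_{-r}=\sum_{0<s<r}P_{s-r}P_{-s}$. Then
\[
P_r=\sum_\gamma Az_\gamma+P_r',\qquad P_{-r}=\sum_{\gamma'}z_{\gamma'}A+P'_{-r},\qquad \pi(P_r'\cB+\cB P'_{-r})\subset\mathfrak a_{<r}.
\]
By induction on $r$, the ideal $\mathfrak a_r+\mathfrak a_{<r}$ is generated by the $g_{\gamma,\gamma'}$ with $f(\gamma)\le r$.

Let $h\in A^+$ be homogeneous. By Lemma~\ref{le:HN} there are $c,c'\in\Bbbk^*$ with
\[
hz_\gamma-cz_\gamma h\in\sum_{l>0}Az_{\gamma+l\delta}+P_r',\qquad
hz_{\gamma'}-c'z_{\gamma'}h\in\sum_{l>0}z_{\gamma'+l\delta}A+P_{-r}' .
\]
Indeed, for suitable $c,c'$ these differences involve only convex compositions that lie above $(\deg h,\gamma)$ and $(\gamma',\deg h)$, respectively, and differ from them. Consequently
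\[
hg_{\gamma,\gamma'}-cc'g_{\gamma,\gamma'}h\in\mathfrak a_{<r}+\sum_{l>0}\bigl(Ag_{\gamma+l\delta,\gamma'}+g_{\gamma,\gamma'+l\delta}A\bigr).
\]

Work modulo the part of $A$ of height greater than $n$. List the remaining $g_{\gamma,\gamma'}$ as $g_1,\dots,g_N$, by increasing $r$, and by decreasing height when $r$ is the same. They generate $A^+$ as an ideal, and $Ag_k\subset g_kA$ modulo the ideal $(g_1,\dots,g_{k-1})$. By induction, $A$ is spanned in heights at most $n$ by the monomials $g_1^{a_1}\cdots g_N^{a_N}$.

For fixed $r$, each of $\gamma$ and $\gamma'$ ranges over a single coset of $\Z\delta$. So there are $O(m)$ elements $g_{\gamma,\gamma'}$ of height $m$. There are $O(1)$ real roots of each height. It follows that $H(u,\dots,u)\le\prod_{m\ge1}(1-u^m)^{-Cm}$ coefficientwise. At $u=e^{-s}$ this gives $\log b(n)\le sn+Cs^{-2}$. Take $s=n^{-1/3}$.
\end{proof}

\section{The classification result}\label{se:main}
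\begin{theorem}\label{th:main}
Let $V$ be a finite-dimensional braided vector space of diagonal type with connected Dynkin diagram, over an arbitrary field. Let $b(n)=\sum_{k\le n}\dim\cB^k(V)$. There are constants $c,C>0$ such that the following hold for all $n\ge1$.
\begin{enumerate}
\item[(1)] If $V$ is of finite type, then $cn^e\le b(n)\le Cn^e$, where $e$ is the number of positive roots $\beta$ with $N_\beta=\infty$.
\item[(2)] If $V$ is of affine type, then $\exp(cn^{1/2})\le b(n)\le\exp(Cn^{2/3})$.
\item[(3)] In all other cases, including those where $V$ does not admit all reflections, $b(n)\ge\exp(cn)$.
\end{enumerate}
\end{theorem}
\begin{proof}
In finite type, $H$ is the finite product $\prod_{\beta\in R_+}(N_\beta)_{t^\beta}$ by Lemma~\ref{le:tits}. This gives (1). The upper bound in (2) is Proposition~\ref{pr:affine}. It remains to prove that a subexponential $V$ which is not of finite type is of affine type and satisfies $b(n)\ge\exp(c\sqrt n)$.

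Write $V$ as the limit of connected specializations $V_m$ over finite fields, as in Section~\ref{ss:limits}. They are subexponential. By Proposition~\ref{pr:finitefield}, each $V_m$ is of finite or affine type, and so is each $(V_m)_{E,J}$ with $|J|=2$. By Lemma~\ref{le:rank2}, the numbers $a_{ij}^E$ of the $V_m$ are uniformly bounded. Hence $V$ admits all reflections, and it has infinitely many real roots.

Each base of $V$ is a base of $V_m$ for large $m$. By Proposition~\ref{pr:bounds}, $V_m$ is therefore of affine type for large $m$, and along a subsequence all $V_m$ have the same vector $\delta$. This vector has positive coordinates in every base of $V$. By the same proposition, the minors of $(\beta,\delta)$ are bounded as $\beta$ runs over the real roots of $V$. So $V$ is of affine type.

Finally, fix $m$ such that $V_m$ is of affine type with this $\delta$. By Proposition~\ref{pr:min} it has real roots $\al_1+kd\delta$ for all $k\ge0$. Hence $H\ge\prod_{k\ge0}(1+t^{\al_1+kd\delta})$ coefficientwise. The first $l$ factors give $b(Cl^2)\ge2^l$, which is the required bound.
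\end{proof}

\begin{coro}\label{co:main}
Let $V$ be a finite-dimensional braided vector space of diagonal type over an arbitrary field. The following are equivalent.
\begin{enumerate}
\item[(1)] $V$ admits all reflections and has a finite root system.
\item[(2)] $\GK\cB(V)<\infty$.
\item[(3)] $\liminf_{n\to\infty}n^{-1/2}\log b(n)=0$.
\end{enumerate}
If $V$ is connected of rank three and the characteristic is $p>0$, they hold exactly when the Dynkin diagram occurs in Table~1, 2 or~3 of~\cite{W3}, for $p=2$, $p=3$ or $p>3$, respectively.
\end{coro}
\begin{proof}
By (F2), $H$ is the product of the Hilbert series of the connected components. So the equivalence follows from Theorem~\ref{th:main}. By~\cite[Theorem~3.1]{W3}, condition (1) in the last case is equivalent to occurrence in those tables.
\end{proof}

In the same way, the lists of~\cite{HW,W4,LYQW} classify the connected diagrams of the other ranks whose Nichols algebras have finite Gelfand--Kirillov dimension in positive characteristic. In characteristic zero, the equivalence of (1) and (2) recovers the main theorem of~\cite{AG2}.

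\begin{remark}
\begin{enumerate}
\item[(1)] The lower bound $\exp(c\sqrt n)$ is optimal in every characteristic. Let $q\in\Bbbk^*\setminus\{\pm1\}$, $q_{11}=q_{22}=q$ and $q_{12}=q_{21}=q^{-1}$. The real roots are those of type $A_1^{(1)}$. The Hilbert series is bounded by the one for an indeterminate $q$ over $\Q$. By~\cite[Theorem~33.1.3]{Lu}, the latter is the Hilbert series of $U(\mathfrak n_+)$ for $\widehat{\mathfrak{sl}}_2$. Since $\mathfrak n_+$ has dimension at most $2$ in each height, $\log b(n)=O(\sqrt n)$.
\item[(2)] We have not decided whether the exponent $2/3$ in Theorem~\ref{th:main}(2) can be replaced by $1/2$ for every $V$ of affine type.
\end{enumerate}
\end{remark}

\end{document}
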